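\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Ma\~n\'e's conjecture in codimension one]{Ma\~n\'e's conjecture in the smooth topology for periodic variational problems of codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a periodic Lagrangian $L(x,u,\nabla u)$, $x\in\R^d$, which is quadratic in $\nabla u$, and fix a cohomology class. We prove that for an open and dense set of $C^\infty$ potentials the ground states in this class have rational slope, and that the periodic ground state is unique and strictly stable. This is the strong form of Ma\~n\'e's conjecture for these Lagrangians, in every dimension $d$.
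\end{abstract}
\maketitle

\section{Introduction}

In this paper we prove Ma\~n\'e's conjecture, for a fixed cohomology class and in the $C^\infty$ topology, for a natural class of periodic variational problems in any number of independent variables. The closest earlier result, due to Bessi and Massart \cite{BM}, is the weak form of the conjecture, in which the class is allowed to move.

Let $\T=\R/\Z$ and $d\geq 1$. By a Lagrangian we mean a function
\[
L(x,u,p)=\tfrac12\, a(x,u)p\cdot p+\omega(x,u)\cdot p+U(x,u),
\qquad (x,u)\in\T^d\times\T,\quad p\in\R^d,
\]
with smooth coefficients, the matrix $a$ being symmetric and positive definite. A potential is a function $V\in C^\infty(\T^d\times\T)$, and we write $L_V=L+V$. The action of a function $u\colon\R^d\to\R$ is the integral of $L_V(x,u,\nabla u)$. When $d=1$ the variable $x$ is time, and $L_V$ is a time-periodic Lagrangian on the circle, of the kind studied in \cite{Ma07}. When $d\geq2$ we are in the codimension one Aubry-Mather theory of Moser \cite{Mo86} and Bangert \cite{Ba}, whose model is the equation $\Delta u=\partial_uV(x,u)$.

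We say $u$ is periodic of slope $\rho\in\Q^d$ if $u(x)-\rho\cdot x$ is $q\Z^d$-periodic for some integer $q\geq1$. The least mean action of such a function is denoted $\beta_V(\rho)$, and the functions that achieve it are the periodic minimizers of slope $\rho$. Their integer translates $u(\cdot+k)+j$, $(k,j)\in\Z^d\times\Z$, are again periodic minimizers. The Minimal Action function $\beta_V$ extends to a convex function on $\R^d$, with Fenchel transform
\[
\alpha_V(c)=\max_{\rho\in\R^d}\,\bigl(c\cdot\rho-\beta_V(\rho)\bigr).
\]
The vector $c$ plays the part of a cohomology class. Subtracting $c\cdot p$ from the Lagrangian does not change the Euler-Lagrange equation, but it selects the minimizers whose slope $\rho$ satisfies $c\in\partial\beta_V(\rho)$. We call these the ground states in the class $c$. The subdifferential $\partial\beta_V(\rho)$ is the face of $\alpha_V$ with slope $\rho$. For Tonelli Lagrangians, the relation between such faces and the closed forms that vanish on the Aubry set is the subject of \cite{Ma03,Ma07}.

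Ma\~n\'e \cite{Mn96,Mn97} predicted that ground states are generically periodic. The \emph{strong} form of his conjecture says that this holds in any prescribed class, for a generic potential. The \emph{weak} form says that, for a generic potential, it holds in an open and dense set of classes. For Tonelli Lagrangians the weak form was proved on surfaces in \cite{Ma03}, and on the circle by Osuna (see \cite{BM}). The work on the strong form that we know of uses perturbations that are small in $C^1$ (Figalli and Rifford \cite{FR}) or in $C^2$ (Contreras \cite{Co}, on surfaces). In codimension one the following is known, for all the Lagrangians considered by Moser.

\begin{theorem}[Bessi-Massart]\label{weak}
For a residual set of potentials $V$, each rational slope has only one periodic minimizer up to integer translations, and the ground states have rational slope for an open and dense set of classes $c$.
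\end{theorem}

This says nothing about a given class, and the exceptional classes cannot be ignored: near an integrable problem, many of them carry foliations by quasi-periodic minimizers, which survive smooth perturbations \cite{Mo88}. Our result is the strong form. A periodic minimizer is called strictly stable if the second variation of its action over a period is positive definite.

\begin{theorem}\label{main}
Let $L$ be a Lagrangian as above and let $c\in\R^d$. The potentials $V$ with the following properties form an open and dense subset of $C^\infty(\T^d\times\T)$:
\begin{itemize}
\item $c$ lies in the interior of $\partial\beta_V(\rho)$ for some $\rho\in\Q^d$;
\item there is only one periodic minimizer of slope $\rho$, up to integer translations, and it is strictly stable.
\end{itemize}
\end{theorem}

For such a $V$ every ground state in the class $c$ has slope $\rho$. It is therefore periodic or asymptotic to a periodic minimizer \cite{Ba}, and all the ground states induce the same current, carried by one closed hypersurface of $\T^{d+1}$ \cite{BM}. Letting $c$ run through a countable dense set, we recover the second half of Theorem \ref{weak} for our Lagrangians. The proof also bounds the period by a power of the size of the perturbation (Proposition \ref{closing}). Our main concern is the case $d\geq 2$, where the Euler-Lagrange equation does not define a flow.

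Since a closed form is not a potential, we cannot simply move $c$. We show in Section \ref{imitation} that a rapidly oscillating potential can imitate a small change of $c$, with an error smaller than any prescribed power of that change. The physical analogue is the drift produced by a travelling wave. To control the error we view one of the variables as time and use the expansion in iterated integrals of Chen \cite{Ch} and Fliess \cite{Fl}, which makes sense even though the Cauchy problem is ill posed. The idea of reaching a missing direction through brackets of a few Fourier modes comes from geometric control theory, see for instance \cite{AS}.

The remaining error is dealt with by the estimate of Section \ref{estimate}: a class for which a rational slope is almost optimal lies close to the face of that slope. This estimate is modelled on Mather's modulus of continuity for the Peierls barrier \cite{Mt}, and its qualitative counterpart is in \cite{Se95}. In Section \ref{minimal} a fixed point argument puts $c$ exactly on a rational face.

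The fact that $L$ is quadratic in $p$ is essential in Lemma \ref{brackets}. We have no substitute for that lemma for general Lagrangians of Moser's type, and we do not prove the conjecture for them.

\section{Preliminaries}

\subsection{Some results of Moser and Senn}
In this section we fix $R>0$ and a set $\mathcal V$ of potentials which is bounded in $C^3$. The letter $C$ denotes constants that depend only on $L$, $R$ and $\mathcal V$. The first two facts below are in Sections 2 to 5 of \cite{Mo86}, and the third is in \cite{Se91}.

\begin{itemize}
\item[(F1)] Let $q\rho\in\Z^d$. The mean action attains its minimum among the functions $u$ such that $u-\rho\cdot x$ is $q\Z^d$-periodic, and neither the minimum nor the minimizers depend on $q$. The minimizers are smooth solutions of the Euler-Lagrange equation. Two distinct minimizers of slope $\rho$ have disjoint graphs.
\item[(F2)] If $V\in\mathcal V$ and $|\rho|\leq R+1$, the gradient of a periodic minimizer of slope $\rho$ is bounded by $C$ in a H\"older norm.
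\item[(F3)] The function $\beta_V$ extends to a convex, superlinear function on $\R^d$.
\end{itemize}

By (F1), the function $u(\cdot+k)+j-u$ has everywhere the sign of its mean value $k\cdot\rho+j$. By Schauder's estimates, the gradients in (F2) are bounded in $C^{1,\gamma}$ for some $\gamma>0$. The difference $w\geq0$ of two such minimizers with the same slope then solves a linear elliptic equation with controlled coefficients, and Harnack's inequality gives
\begin{equation}\label{harnack}
w(x)+|\nabla w(x)|\leq C\,w(0)\qquad\text{for } x\in[0,1]^d.
\end{equation}

Clearly $|\beta_V-\beta_{V'}|\leq\|V-V'\|_{C^0}$. Also, if $\rho\in\Q^d$ and $u$ is any Lipschitz function such that $u-\rho\cdot x$ is bounded, then
\begin{equation}\label{lower}
\liminf_{T\to\infty}\ (2T)^{-d}\int_{[-T,T]^d}L_V(x,u,\nabla u)\,dx\ \geq\ \beta_V(\rho).
\end{equation}
Indeed, on a large cube whose side is a multiple of the denominator of $\rho$, we may interpolate between $u$ and $\rho\cdot x$ near the boundary, at a cost $O(T^{d-1})$, and then extend periodically.

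We denote by $\beta_V'(\rho;v)$ the one-sided derivative of $\beta_V$ at $\rho$ in the direction $v$. As a function of $v$, it is the support function of $\partial\beta_V(\rho)$.

\subsection{An estimate}\label{estimate}

\begin{lemma}\label{cut}
Let $V\in\mathcal V$, $|\rho|\leq R$, $q\rho\in\Z^d$ and $|v|\leq1$. Let $n\geq2$ be an integer and $T=1/(qn)$. Then
\[
\frac{\beta_V(\rho+Tv)-\beta_V(\rho)}{T}\leq\beta_V'(\rho;v)+\frac Cn .
\]
\end{lemma}

The point is that $C$ does not depend on $q$.

\begin{proof}
By continuity we may assume $v\in\Q^d$. We write $\beta=\beta_V$. Take an integer $M\geq n$, set $\eps=1/(qM)$ and $\rho'=\rho+\eps v$, and let $u$ be a periodic minimizer of slope $\rho'$. Slice $\R^d$ into slabs on which $v\cdot x$ varies by one. Compared with the slope $\rho$, the function $u$ rises by $1/q$ every $M$ slabs. We shall obtain the same rise in $n$ slabs, by cutting out pieces which can be closed up into functions of slope $\rho$.

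The numbers $k\cdot\rho'+j$, $(k,j)\in\Z^d\times\Z$, form a discrete subgroup of $\R$. For $\tau\in\R$ let $u_\tau=u(\cdot+k)+j$, where $k\cdot\rho'+j$ is the largest of these numbers not exceeding $\tau$. Then $u_\tau$ is well defined and non-decreasing in $\tau$, and
\begin{equation}\label{equiv}
u_\tau(x+k)+j=u_{\tau+k\cdot\rho'+j}(x),\qquad u_\tau(x)=\rho'\cdot x+\tau+O(1).
\end{equation}

Given integers $i,i'$ and $0\leq j<q$, and given $x\in\R^d$, $s\in[0,1]$, put
\[
\tau=\frac jq+\eps(i+s-v\cdot x),\qquad \tau'=\frac jq+\eps(i'+s-v\cdot x),\qquad w=u_{\tau'}-u_\tau .
\]
Define
\[
\Lambda(x;i,i')=\frac1q\sum_{j=0}^{q-1}\int_0^1L_V\bigl(x,\ u_\tau+sw,\ \nabla u_\tau+s\nabla w+wv\bigr)\,ds ,
\]
where the functions and their gradients are evaluated at $x$, with $\tau,\tau'$ held fixed when differentiating. By \eqref{equiv}, and because $k\cdot\rho\in\frac1q\Z$ for $k\in\Z^d$, the function $\Lambda$ is $\Z^d$-periodic in $x$. It is also unchanged when $M$ is added to both $i$ and $i'$. Let $A(i,i')$ be its integral over $[0,1]^d$. This is the mean cost of a slab across which we pass from one translate of $u$ to another. It has three properties.

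\smallskip
(a) \emph{We have $\sum_{i=0}^{M-1}A(i,i)=M\beta(\rho')$.}

As $j,i,s$ vary, $\tau$ covers an interval of length one uniformly. So $\frac1M\sum_i\Lambda(x;i,i)$ is the average over $\tau\in[0,1]$ of $L_V(x,u_\tau,\nabla u_\tau)$. Each $u_\tau$ has mean action $\beta(\rho')$, and (a) follows.

\smallskip
(b) \emph{Let $(i_z)_{z\in\Z}$ be integers with $i_{z+l}=i_z+eM$ for all $z$, where $l\geq1$ and $e\in\{0,1\}$. Then}
\[
\sum_{z=0}^{l-1}A(i_z,i_{z+1}-1)\geq l\,\beta\Bigl(\rho+\frac{e}{ql}v\Bigr).
\]

For $\xi\in[0,l]$ and $0\leq j<q$, set $\tau_z=j/q+\eps(i_z-z-\xi)$. Define
\[
\tilde u(x)=(1-s)\,u_{\tau_z}(x)+s\,u_{\tau_{z+1}}(x)
\quad\text{when } v\cdot x-\xi=z+s,\ z\in\Z,\ s\in[0,1[.
\]
The function $\tilde u$ is Lipschitz, and $\tilde u-(\rho+\frac{e}{ql}v)\cdot x$ is bounded by \eqref{equiv}. The numbers $\tau_z$ and $\tau_{z+1}$ are the numbers $\tau$ and $\tau'$ attached above to $i=i_z$ and $i'=i_{z+1}-1$. Hence, for fixed $x$, the average of $L_V(x,\tilde u,\nabla\tilde u)$ over $\xi$ and $j$ is $\frac1l\sum_{z=0}^{l-1}\Lambda(x;i_z,i_{z+1}-1)$. Now (b) follows from \eqref{lower} and Fatou's lemma.

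\smallskip
(c) \emph{There are weights $m_0,\dots,m_{M-1}\geq0$, with sum $2D$ where $D=d+1$, such that for $0\leq i<i'<M$}
\[
A(i,i')+A(i',i)\leq A(i,i)+A(i',i')+\frac Cq\,(m_i+\dots+m_{i'})^2 .
\]

The function $G(i)=\sum_{j=0}^{q-1}u_{j/q+\eps i}(0)$ is non-decreasing and satisfies $G(i+M)=G(i)+1$. Put $m_i=G(i+D)-G(i-D)$. Let $x\in[0,1]^d$ and
\[
J=(u_\tau,\nabla u_\tau),\qquad J'=(u_{\tau'},\nabla u_{\tau'}),\qquad \Delta=(sw,\ s\nabla w+wv).
\]
The integrands of $A(i,i')$ and $A(i',i)$ are $L_V(x,J+\Delta)$ and $L_V(x,J'-\Delta)$. Since $0\leq w\leq1$, all the gradients involved are bounded by $C$. So, using \eqref{harnack},
\[
L_V(x,J+\Delta)+L_V(x,J'-\Delta)-L_V(x,J)-L_V(x,J')\leq C\bigl(|J'-J|+|\Delta|\bigr)|\Delta|\leq C\,w(0)^2 .
\]
As $|s-v\cdot x|\leq D$, we have
\[
w(0)\leq w_j:=u_{j/q+\eps(i'+D)}(0)-u_{j/q+\eps(i-D)}(0).
\]
Finally $\sum_jw_j=G(i'+D)-G(i-D)\leq m_i+\dots+m_{i'}$, so $\sum_jw_j^2$ is at most the square of this sum. This proves (c).

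\smallskip
Now divide $\{0,\dots,M-1\}$ into intervals, from left to right. Each interval is taken as long as possible subject to being a single point or having weight at most $8D/n$. Two consecutive intervals have total weight greater than $8D/n$, so there are at most $n/2+1\leq n$ intervals. After subdividing further we may assume there are exactly $n$, with left endpoints $0=i_0<\dots<i_{n-1}$. Put $i_n=M$.

Let $\{i,\dots,i'\}$ be one of the intervals, with $i<i'$. Apply (b), with $e=0$, to the periodic repetition of $i+1,\dots,i'$:
\[
\sum_{i<z<i'}A(z,z)+A(i',i)\geq(i'-i)\,\beta(\rho).
\]
Together with (c), this gives
\[
A(i,i')+(i'-i)\,\beta(\rho)\leq\sum_{z=i}^{i'}A(z,z)+\frac Cq\cdot\frac{8D}{n}\,(m_i+\dots+m_{i'}).
\]
The same inequality is trivial when $i=i'$. Add these inequalities over all the intervals. On the left use (b), with $e=1$ and the sequence $(i_z)$, and on the right use (a). We obtain
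\[
n\,\beta(\rho+Tv)+(M-n)\,\beta(\rho)\leq M\beta(\rho+\eps v)+\frac{C}{qn},
\]
that is,
\[
\frac{\beta(\rho+Tv)-\beta(\rho)}{T}\leq\frac{\beta(\rho+\eps v)-\beta(\rho)}{\eps}+\frac Cn .
\]
It remains to let $M$ go to infinity.
\end{proof}

\subsection{Consequence of the estimate}
The defect
\[
\delta_V(\rho,c)=\beta_V(\rho)-c\cdot\rho+\alpha_V(c)
\]
is non-negative, and vanishes exactly when $c\in\partial\beta_V(\rho)$.

\begin{lemma}\label{defect}
Let $V\in\mathcal V$, $|\rho|\leq R$, $q\rho\in\Z^d$, and let $n\geq2$ be an integer. If $\delta_V(\rho,c)\leq 1/(qn^2)$, then
\[
\dist\bigl(c,\partial\beta_V(\rho)\bigr)\leq C/n.
\]
\end{lemma}

\begin{proof}
Let $T=1/(qn)$ and $|v|\leq1$. Since $\delta_V(\rho+Tv,c)\geq0$, Lemma \ref{cut} gives
\[
c\cdot v\leq\frac{\beta_V(\rho+Tv)-\beta_V(\rho)}{T}+\frac{\delta_V(\rho,c)}{T}\leq\beta_V'(\rho;v)+\frac{C+1}{n}.
\]
The lemma follows, because $\beta'_V(\rho;\cdot)$ is the support function of $\partial\beta_V(\rho)$.
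\end{proof}

\section{Potentials that imitate cohomology classes}\label{imitation}

Adding $b\cdot p$ to the Lagrangian adds $b\cdot\rho$ to the Minimal Action. The next proposition achieves almost the same effect with potentials.

\begin{proposition}\label{imitate}
Let $V$ be a potential, let $r\geq3$ and $N\geq1$ be integers, and let $R>0$. There is a constant $C$ with the following property. For every small enough $h$ with $1/h\in\N$, there is a continuous family of potentials $V_b$, defined for $b\in\R^d$, $|b|\leq h^{2r+7}$, such that $\|V_b-V\|_{C^r}\leq Ch$ and
\[
\bigl|\beta_{V_b}(\rho)-\beta_{V_0}(\rho)-b\cdot\rho\bigr|\leq Ch^N\qquad\text{for }|\rho|\leq R.
\]
\end{proposition}

Note that $V_0$ is not $V$, and that the exponent $2r+7$ does not depend on $N$. In this section constants may depend on $L,V,r,N,R$, but never on $h$, $b$ or $\rho$.

\subsection{Brackets}
Write $x=(t,x')$ with $t=x_1$, and $\dot u=\partial_tu$. The derivatives with respect to $x'$ are called tangential and denoted $\partial'^\nu$. When $d=1$ there are none. Put $\kappa=1/a_{11}$. For any potential $W$, the Euler-Lagrange equation of $L_{V+W}$ reads
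\begin{equation}\label{EL}
\ddot u=-\kappa\Bigl(2\sum_{j\geq2}a_{1j}\partial_j\dot u+\sum_{j,l\geq2}a_{jl}\partial_j\partial_lu+Q(x,u,\nabla u)\Bigr)+\kappa\,\partial_uW ,
\end{equation}
where $Q$ is a polynomial in $\nabla u$ with smooth periodic coefficients, independent of $W$.

Let $\mathcal P$ be the algebra of polynomials in the symbols $\partial'^\nu u$ ($|\nu|\geq1$) and $\partial'^\nu\dot u$ ($|\nu|\geq0$), with coefficients that are smooth functions of $(x,u)\in\T^{d+1}$. We define derivations of $\mathcal P$, commuting with total tangential differentiation, as follows:
\begin{itemize}
\item $D_0t=1$, $D_0x'=0$, $D_0u=\dot u$, and $D_0\dot u$ is the right-hand side of \eqref{EL} with $W=0$;
\item for $f\in C^\infty(\T^{d+1})$: $D_fx=0$, $D_fu=0$, and $D_f\dot u=\kappa\,\partial_uf$.
\end{itemize}
If $W=\sum_j\theta_j(t)g_j(x,u)$ and $F\in\mathcal P$, then along any smooth solution of \eqref{EL}
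\begin{equation}\label{evol}
\frac{d}{dt}F=D_0F+\sum_j\theta_j(t)\,D_{g_j}F .
\end{equation}

\begin{lemma}\label{brackets}
Each of $\partial_1u,\dots,\partial_du$ is a finite sum of elements of $\mathcal P$ of the form $D_fD_0^2g$ or $D_fD_0^3g$, with $f,g\in C^\infty(\T^{d+1})$.
\end{lemma}

\begin{proof}
These expressions are bilinear in $(f,g)$, so we may use complex functions and take real parts at the end. Let $\mathcal S$ be their span. Take $k\in\Z^d$ with $k_1=0$, take $\zeta\in C^\infty(\T^{d+1})$, and set
\[
\phi=u+k\cdot x,\qquad f=e^{i\mu\phi},\qquad g=\zeta e^{-i\mu\phi},\qquad \mu\in2\pi\Z .
\]
The exponentials cancel in $D_fD_0^ng$, which is thus a polynomial in $\mu$ with coefficients in $\mathcal P$. By interpolation, all these coefficients lie in $\mathcal S$ when $n=2,3$. Let us compute the leading ones. We write $\nabla\phi=\nabla u+k$ and
\[
\sigma_1=\kappa\sum_{j\geq2}a_{1j}\partial_j\phi,\qquad \sigma_2=\kappa\sum_{j,l\geq2}a_{jl}\partial_j\phi\,\partial_l\phi .
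\]
To leading order in $\mu$, the derivative $\partial_j$ acts on $f$ as multiplication by $i\mu\,\partial_j\phi$. So the definitions give, for $l=1,2,3$,
\[
D_fD_0^lu=\bigl(\kappa(i\mu)^lz_l+O(\mu^{l-1})\bigr)f,\qquad z_1=1,\quad z_2=-2\sigma_1,\quad z_3=4\sigma_1^2-\sigma_2 .
\]
Next, with $E=e^{-i\mu\phi}$,
\begin{align*}
D_0^2E&=\bigl((i\mu)^2\dot u^2-i\mu D_0^2u\bigr)E,\\
D_0^3E&=\bigl(-(i\mu)^3\dot u^3+3(i\mu)^2\dot u\,D_0^2u-i\mu D_0^3u\bigr)E .
\end{align*}
The terms of $D_fD_0^ng$ in which $D_0$ falls on $\zeta$ have degree at most $n$ in $\mu$. Since $\dot u+\sigma_1=\kappa(a\nabla\phi)_1$ and $\dot u^2+2\dot u\sigma_1+\sigma_2=\kappa\,a\nabla\phi\cdot\nabla\phi$, we find
\begin{align*}
D_fD_0^2g&=(i\mu)^3\zeta\kappa\,(2\dot u-z_2)+O(\mu^2)\\
&=2(i\mu)^3\zeta\kappa^2(a\nabla\phi)_1+O(\mu^2),\\
D_fD_0^3g&=\mu^4\zeta\kappa\,(-3\dot u^2+3\dot uz_2-z_3)+O(\mu^3)\\
&=\mu^4\zeta\kappa^2\bigl(a\nabla\phi\cdot\nabla\phi-4\kappa(a\nabla\phi)_1^2\bigr)+O(\mu^3).
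\end{align*}
The first formula, with $k=0$, shows that $\zeta(a\nabla u)_1\in\mathcal S$ for every $\zeta$. For $j\geq2$, let $e_j$ be the $j$-th basis vector, and subtract the second formula with $k=-e_j$ from the same formula with $k=e_j$. This shows that
\[
\zeta\kappa^2\bigl((a\nabla u)_j-4\kappa a_{1j}(a\nabla u)_1\bigr)\in\mathcal S .
\]
Hence $\zeta(a\nabla u)_j\in\mathcal S$ for all $j$ and all $\zeta$. Taking for $\zeta$ the entries of $a^{-1}$ proves the lemma.
\end{proof}

Let $g_1,\dots,g_m$ be all the real functions $f$ and $g$ used in Lemma \ref{brackets}, and write $D_j=D_{g_j}$. For a word $w=j_1\dots j_l$ in the alphabet $\{0,1,\dots,m\}$, put $|w|=l$ and $D_w=D_{j_1}\cdots D_{j_l}$. Let $\mathcal W$ be the set of words $j00$ and $j000$ with $1\leq j\leq m$. The lemma provides real numbers $\gamma_{w',j}(b)$, linear in $b\in\R^d$, such that
\begin{equation}\label{identity}
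b\cdot\nabla u=\sum_{w'\in\mathcal W}\sum_{j=1}^m\gamma_{w',j}(b)\,D_{w'}g_j\qquad\text{in }\mathcal P.
\end{equation}

\subsection{Iterated integrals}
A profile is an $m$-tuple $\Theta=(\Theta_1,\dots,\Theta_m)$ of integrable functions on $[0,1]$. We always put $\Theta_0=1$. The iterated integrals of $\Theta$ are defined by
\[
S_\emptyset=1,\qquad S_{wj}(y)=\int_0^yS_w(y')\,\Theta_j(y')\,dy'\qquad(0\leq j\leq m).
\]

\begin{lemma}\label{indep}
For every $K$ there is a profile with components in $C_c^\infty(]0,1[)$ whose iterated integrals $S_w$, $|w|<K$, are linearly independent on $[0,1]$.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the free associative algebra on $X_0,\dots,X_m$, modulo the words of length at least $K$. The curve $S(y)=\sum_wS_w(y)X_w$ consists of invertible elements of $\mathcal T$ and solves $S'=S\,(X_0+\sum_{j\geq1}\Theta_jX_j)$. We want this curve to span $\mathcal T$.

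Suppose a piecewise constant profile has been chosen on $[0,y_0]$, with $y_0<1$, and that a non-zero linear form $\ell$ vanishes on $S([0,y_0])$. By extending the profile we can reach any point
\[
S(y_0)\,e^{s_1Y_1}\cdots e^{s_KY_K},\qquad Y_i\in X_0+\mathrm{span}(X_1,\dots,X_m),\quad s_i\geq0\text{ small}.
\]
If $\ell$ vanished at all these points, differentiating at $s=0$ would give $\ell(S(y_0)Y_1\cdots Y_l)=0$ for $0\leq l\leq K$. The products $Y_1\cdots Y_l$ span $\mathcal T$ and $S(y_0)$ is invertible, so this is impossible. Thus we can enlarge the span of the curve, and after finitely many steps the span is $\mathcal T$.

The curve then spans $\mathcal T$ with finitely many of its points, which depend continuously on $\Theta\in L^1$. So we may replace the profile by a smooth one with compact support.
\end{proof}

\subsection{Proof of Proposition \ref{imitate}}
Let $K=N+4$ and let $\Theta^*$ be given by Lemma \ref{indep}. Denote by $\langle\cdot,\cdot\rangle$ the scalar product of $L^2(0,1)$. Choose a finite-dimensional space $\mathcal E\subset C_c^\infty(]0,1[)$ on which the linear forms $\langle\cdot,S_w\rangle$, $|w|<K$, are a basis of the dual. They remain a basis for all profiles $\Theta$ in a compact neighborhood $\mathcal U$ of $\Theta^*$ in the affine space $\Theta^*+\mathcal E^m$. Extend profiles to $\R$ with period one, and set
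\[
W_\Theta(x,u)=h^{r+1}\sum_{j=1}^m\Theta_j(t/h)\,g_j(x,u).
\]
This is a potential, it is linear in $\Theta$, and $\|W_\Theta\|_{C^r}\leq Ch$ for $\Theta\in\mathcal U$.

\medskip
\emph{Step 1: bounds.} Let $\Theta\in\mathcal U$, and let $u$ be a periodic minimizer for $V+W_\Theta$, of slope $|\rho|\leq R$. We claim that every fixed $F\in\mathcal P$ is bounded along $u$, uniformly in $h$, $\Theta$ and $\rho$.

By (F2), $\nabla u$ is uniformly bounded. All the derivatives of $W_\Theta$ with respect to $x'$ and $u$ are uniformly bounded too. Write \eqref{EL} as $\sum a_{jl}\partial_j\partial_lu=\partial_uW_\Theta-Q$ and apply $\partial'^\nu$. We find that $\sum a_{jl}\partial_j\partial_l\partial'^\nu u$ is a polynomial, with bounded coefficients, in the first and second derivatives of the functions $\partial'^{\nu'}u$, $|\nu'|<|\nu|$. The coefficients $a_{jl}(x,u(x))$ are uniformly Lipschitz. By induction on $|\nu|$, the interior $L^p$ estimates bound the first and second derivatives of $\partial'^\nu u$ in $L^p$ of every unit cube, for every finite $p$. Hence $\nabla\partial'^\nu u$ is uniformly bounded, and the claim follows.

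\medskip
\emph{Step 2: expansion in a layer.} Fix $t_0\in h\Z$ and $x'$. For $F\in\mathcal P$ and $y\in[0,1]$, let $F(y)$ be the value of $F$ along $u$ at the point $(t_0+hy,x')$. Put $\lambda_0=h$ and $\lambda_j=h^{r+2}$ for $j\geq1$, and let $\lambda_w$ be the product of the $\lambda_j$ over the letters of $w$. By \eqref{evol},
\[
F(y)=F(0)+\sum_{j=0}^m\lambda_j\int_0^y\Theta_j(y')\,(D_jF)(y')\,dy' .
\]
Iterate this identity $l$ times and bound the remainder by Step 1:
\begin{equation}\label{chen}
F(y)=\sum_{|w|<l}\lambda_wS_w(y)\,(D_wF)(0)+O(h^l).
\end{equation}

\medskip
\emph{Step 3: a vector field on profiles.} For $\Theta\in\mathcal U$ and $|b|\leq h^{2r+7}$, define $Z=Z_b(\Theta)\in\mathcal E^m$ by the linear equations
\begin{equation}\label{moments}
\langle Z_j,S_{w''}\rangle=\sum_{ww'=w'',\ w'\in\mathcal W}\frac{\gamma_{w',j}(b)}{h^{r+1}\lambda_{w'}}\,\langle1,S_w\rangle
\qquad(1\leq j\leq m,\ |w''|<K),
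\end{equation}
where the iterated integrals are those of $\Theta$. The vector $Z_b(\Theta)$ is smooth in $\Theta$ and linear in $b$. Since $\lambda_{w'}\geq h^{r+5}$ for $w'\in\mathcal W$, we have $|Z_b(\Theta)|\leq C|b|h^{-2r-6}\leq Ch$.

Use in turn \eqref{chen} for $F=g_j$, then \eqref{moments}, then \eqref{chen} for $F=D_{w'}g_j$ with $l=K-|w'|\geq N$, and finally \eqref{identity}:
\begin{align*}
h^{r+1}\sum_j\int_0^1Z_j(y)g_j(y)\,dy
&=h^{r+1}\sum_j\sum_{|w''|<K}\lambda_{w''}\langle Z_j,S_{w''}\rangle(D_{w''}g_j)(0)+O(h^N)\\
&=\sum_{j,w'}\gamma_{w',j}(b)\sum_{|w|<K-|w'|}\lambda_w\langle1,S_w\rangle(D_wD_{w'}g_j)(0)+O(h^N)\\
&=\int_0^1(b\cdot\nabla u)(y)\,dy+O(h^N).
\end{align*}
Now average over $t_0$ and $x'$. The mean value of $\nabla u$ is $\rho$, so
\begin{equation}\label{mean}
\text{the mean value of }W_{Z_b(\Theta)}(x,u(x))\text{ is }\ b\cdot\rho+O(h^N).
\end{equation}

\medskip
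\emph{Step 4: integration.} Let $s\mapsto\Theta^b(s)$ be the integral curve of $Z_b$ starting at $\Theta^*$. For small $h$ it stays in $\mathcal U$ for $0\leq s\leq1$, and it depends continuously on $b$. Put $V_b=V+W_{\Theta^b(1)}$, so that $V_0=V+W_{\Theta^*}$ and $\|V_b-V\|_{C^r}\leq Ch$.

Let $\rho$ be rational, $|\rho|\leq R$, and let $\varphi(s)$ be the Minimal Action at $\rho$ for the potential $V+W_{\Theta^b(s)}$. The function $\varphi$ is Lipschitz. Let $s$ be a point where it is differentiable, and let $u$ be a periodic minimizer for that value of the parameter. As the parameter varies, the mean action of $u$ stays above $\varphi$, and it equals $\varphi$ at $s$. So $\varphi'(s)$ is the mean value of $W_{Z_b(\Theta^b(s))}(x,u(x))$. By \eqref{mean}, $\varphi'(s)=b\cdot\rho+O(h^N)$. Integrating from $0$ to $1$ proves the required estimate for rational $\rho$, and the general case follows by continuity. \qed

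\section{Minimal Action}\label{minimal}

\subsection{Reaching a rational face}

\begin{proposition}\label{closing}
Let $V$ be a potential, $c\in\R^d$ and $r\geq3$. There is a constant $C$ such that, for every small enough $h$ with $1/h\in\N$, there exist a potential $V'$ and a slope $\rho\in\Q^d$, with denominator at most $h^{-3d(2r+8)}$, which satisfy
\[
\|V'-V\|_{C^r}\leq Ch\qquad\text{and}\qquad c\in\partial\beta_{V'}(\rho).
\]
\end{proposition}

\begin{proof}
Let $\mathcal V$ be the set of potentials within $C^3$-distance one of $V$. By superlinearity there is an $R$ such that, for $V'\in\mathcal V$ and $|c'-c|\leq1$, the function $\rho\mapsto\beta_{V'}(\rho)-c'\cdot\rho$ attains its minimum only where $|\rho|\leq R-1$. Being convex and locally uniformly bounded, these functions are uniformly Lipschitz on the ball of radius $R$. Set
\[
\eta=h^{2r+7},\qquad n=h^{-2r-8},\qquad N=(2r+8)(3d+3),
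\]
and let $V_b$, $|b|\leq\eta$, be given by Proposition \ref{imitate}. For small $h$ all the $V_b$ lie in $\mathcal V$.

Choose $\rho_0$ with $c\in\partial\beta_{V_0}(\rho_0)$. By Dirichlet's theorem there are $q\leq n^{3d}$ and $\rho\in\frac1q\Z^d$ with $|\rho-\rho_0|\leq\sqrt d/(qn^3)$. Then $\delta_{V_0}(\rho,c)\leq C/(qn^3)$. Since $h^N=n^{-3d-3}\leq1/(qn^3)$, Proposition \ref{imitate} gives, for all $|b|\leq\eta$ and small $h$,
\[
\delta_{V_b}(\rho,c+b)\leq\delta_{V_0}(\rho,c)+Ch^N\leq\frac{C}{qn^3}\leq\frac1{qn^2}.
\]
By Lemma \ref{defect},
\[
\dist\bigl(c+b,\partial\beta_{V_b}(\rho)\bigr)\leq C/n=Ch\eta\leq\eta .
\]
Therefore the compact convex set
\[
\Phi(b)=\bigl\{\,b'\in\R^d:\ |b'|\leq\eta,\ \ c+b-b'\in\partial\beta_{V_b}(\rho)\,\bigr\}
\]
is not empty. The graph of $\Phi$ is closed, because $\beta_{V_b}$ depends continuously on $b$ in the uniform norm. Kakutani's fixed point theorem provides a $b$ with $b\in\Phi(b)$. This means that $c\in\partial\beta_{V_b}(\rho)$, and we take $V'=V_b$.
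\end{proof}

\subsection{Proof of Theorem \ref{main}: density}
Since $r$ is arbitrary in Proposition \ref{closing}, the potentials for which $c$ lies on a rational face are dense in $C^\infty(\T^{d+1})$. So let $c\in\partial\beta_V(\rho)$ with $\rho\in\Q^d$, and let $u$ be a periodic minimizer of slope $\rho$. By (F1) its graph projects to a closed embedded hypersurface $\Sigma$ of $\T^{d+1}$. Following \cite{Mn96}, take a potential $W\geq0$, as small as we please in $C^\infty$, which vanishes exactly on $\Sigma$ and satisfies $\partial_u^2W>0$ there.

Then $\beta_{V+W}(\rho)=\beta_V(\rho)$. A periodic minimizer of slope $\rho$ for $V+W$ must have its graph in $\Sigma$, so it is an integer translate of $u$. The second variation at $u$ was non-negative for $V$, and $W$ makes it positive definite.

To see that $c$ is now interior to the face, we use a closed form supported away from $\Sigma$, as in the proof of the inclusion $E_0\subset\mathrm{Vect}\,F_0$ in \cite{Ma07}. The class of $du-\rho\cdot dx$ vanishes on the loops of $\Sigma$, so it contains a closed one-form $\vartheta$ which is zero near $\Sigma$. Let $u'$ be a periodic minimizer for $V+W$ with slope $\rho'$, $|\rho'-\rho|\leq1$. The pull-back of $\vartheta$ by $x\mapsto(x,u'(x))$ has mean value $\rho'-\rho$. By (F2), and because $W$ is positive on the support of $\vartheta$, this pull-back is bounded pointwise by a constant times $W(x,u'(x))$. Hence there is an $\eps>0$, independent of $\rho'$, such that the mean value of $W(x,u'(x))$ is at least $\eps|\rho'-\rho|$. Consequently
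\[
\beta_{V+W}(\rho')\geq\beta_V(\rho')+\eps|\rho'-\rho|\geq\beta_{V+W}(\rho)+c\cdot(\rho'-\rho)+\eps|\rho'-\rho| .
\]
By continuity and convexity, the resulting lower bound for $\beta_{V+W}$ holds for all $\rho'\in\R^d$. So $\partial\beta_{V+W}(\rho)$ contains the ball of center $c$ and radius $\eps$, and $V+W$ has both properties of the theorem.

\subsection{Proof of Theorem \ref{main}: openness}
Suppose $V$ has both properties, with slope $\rho$ and periodic minimizer $u$. Let $\partial\beta_V(\rho)$ contain the closed ball of center $c$ and radius $\eps$. For $c'$ in this ball,
\[
\delta_{V'}(\rho,c')\leq2\|V'-V\|_{C^0}.
\]
By Lemma \ref{defect}, if $V'$ is close enough to $V$ in $C^3$, every such $c'$ lies within $\eps/2$ of $\partial\beta_{V'}(\rho)$. Comparing support functions, we see that $\partial\beta_{V'}(\rho)$ contains the ball of center $c$ and radius $\eps/2$.

As $V'$ tends to $V$ in $C^3$, the periodic minimizers of slope $\rho$ for $V'$, translated so that their value at $0$ lies in $[0,1]$, are precompact in $C^2$. Their limits are periodic minimizers for $V$, hence integer translates of $u$. Since $u$ is strictly stable, the implicit function theorem shows that for $V'$ close to $V$ there is only one periodic solution of slope $\rho$, with the period of $u$, near $u$, and that it is strictly stable. So $V'$ has both properties. \qed

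\end{document}
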